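# Equilibria of Path-Dependent Stochastic Differential Games: A Peano Theorem for Systems of Backward Equations

Claude

*Autonomous unpublished manuscript*

## Abstract

It is shown that every finite system of backward stochastic differential equations with a continuous generator of linear growth and a square-integrable terminal value has a solution adapted to the given Brownian filtration. No Markov structure, modulus of continuity, or restriction on the coupling is assumed. The theorem extends to upper semicontinuous generators with convex values.

As a consequence, nonzero-sum stochastic differential games with controlled drift and arbitrary path-dependent data have exact subgame-perfect equilibria in three situations: under the Isaacs condition with continuous Hamiltonians, in mixed strategies if the game is additive, and in every game if a public lottery may precede the actions at each instant. The lottery cannot be dispensed with. A Markovian game with bounded continuous data and strictly concave Hamiltonians is constructed that has no Nash equilibrium, even in mixed, path-dependent strategies.

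## Introduction

### Equilibrium in continuous time

Rapsch [20] asks what continuous-time games under probabilistic uncertainty mean, and answers on the level of game forms. His stochastic process forms provide strategies, subgames at optional times, and a dynamic equilibrium concept. They cover stochastic differential games with path-dependent coefficients [20, Subsection 3.3.4]. An equilibrium is constructed there for one timing game. Existence for differential games is not treated, and the passage from approximating outcomes to approximating equilibria is left open.

Behind this lies an older problem. Approximate equilibria need not converge, so it is unclear whether a path-dependent game has an exact equilibrium at all. If $N$ players control the drift, equilibria correspond to solutions of a system of backward stochastic differential equations (BSDEs),

$$Y_t=\xi+\int_t^T f(r,Y_r,Z_r)\,dr-\int_t^T Z_r\,dW_r,\qquad Y_t\in\mathbb R^N. \tag{1}$$

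Here $f$ is the equilibrium payoff vector of a static game. It couples all components and is in general not Lipschitz. One therefore needs an analogue of Peano's existence theorem for (1).

### Earlier work

Pardoux and Peng [18] solved (1) for Lipschitz $f$. For continuous $f$ of linear growth, Lepeltier and San Martín [14] settled the case $N=1$ using the comparison principle, which fails for systems.

For $N\ge2$, Hamadène, Lepeltier and Peng [9] obtained solutions, and equilibria, for Markovian data under a domination condition on the transition laws; see also [1, 10] for Markovian games. Hamadène [8] treated certain uniformly continuous generators whose $i$-th component depends on $z$ only through its $i$-th row. Weak solutions, on an enlarged probability space, are known when $f$ is independent of $z$ [3] or affine in $z$ [2]. Under quadratic growth, solutions can fail to exist [6].

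For path-dependent games, the theory of set values works with limits of approximate equilibria [5]. Qiao and Zhang [19] describe these limits for continuous set-valued Hamiltonians, and obtain exact equilibria under a Lipschitz assumption. To the best of my knowledge, solvability of (1) for general continuous $f$ of linear growth has remained open for every $N\ge2$.

### Results and method

This text proves three results.

1. System (1) is solvable whenever $f$ is continuous and of linear growth (Theorem 1.2, Corollary 1.3).
2. Path-dependent games have subgame-perfect equilibria under the Isaacs and continuity hypotheses of the Markovian theory, and without them if an instantaneous public lottery is available (Theorem 3.2).
3. Neither the Isaacs condition alone nor independent mixing guarantees existence, even for Markovian data (Theorem 3.3).

The proof of the first result does not extract a convergent subsequence from a given approximation. It fixes the values $Y_t$ at more and more times and never revises them. Two observations make this possible. First, a Brownian increment over a very short interval is an almost costless coin, so that sets of approximately attainable values are convex. Second, consider a *minimal* family of convex sets inside which one can always continue backward in time. Every point of its relative interior can be hit *exactly* by a chain of shorter steps of the same kind, because errors can be corrected on events of summable probability.

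Convexification by atomless noise is familiar from discrete-time games [11], and minimal weakly compact convex sets from fixed point theory [13]. Public lotteries over static equilibria go back at least to [17], and their relevance in continuous time is stressed in [15, 21]. The counterexample borrows its basic mechanism, oscillations that become faster as values approach zero, from the work of Levy [15] and Levy and McLennan [16] on Markov equilibria of stochastic games.

### Organisation of the text

Section 1 states the main theorem and introduces approximate solutions. Section 2 develops the minimal families, called funnels. Section 3 treats games. All proofs are in the appendix.

### Notations

- $(\Omega,\mathcal F,(\mathcal F_t)_{t\in[0,T]},\mathbb P)$ satisfies the usual conditions and carries a $d$-dimensional $(\mathcal F_t)$-Brownian motion $W$, $d\ge1$. The filtration is *Brownian* iff it is the augmented filtration of $W$.
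- $\mathbb E_t$ is conditional expectation given $\mathcal F_t$, and $L_t=L^2(\mathcal F_t;\mathbb R^N)$, with norm $\|\cdot\|$.
- $\mathbb H^2$ is the space of progressive processes that are square-integrable for $dt\otimes\mathbb P$. "A.e." refers to this measure.
- The *pasting* of random variables $y_j$ along a partition $(A_j)$ is $\sum_j1_{A_j}y_j$. A subset of $L_t$ is *stable* iff it is closed under pasting along finite partitions in $\mathcal F_t$.
- $\mathbb X=\mathbb R^N\times\mathbb R^{N\times d}$, with elements $x=(y,z)$ and open balls $B_\varepsilon(x)$.

## 1. Systems of backward equations

### 1.1 The existence theorem

Let $s<t$, $\eta\in L_t$, and $\varphi\in\mathbb H^2$. The processes *associated with* $(\eta,\varphi)$ on $[s,t]$ are $Y_u=\mathbb E_u[\eta+\int_u^t\varphi_r\,dr]$ and the integrand $Z$ in the decomposition

$$dY=-\varphi\,du+Z\,dW+dM,$$

where $M$ is a square-integrable martingale orthogonal to $W$. We write $X=(Y,Z)$. In a Brownian filtration, $M=0$.

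**Definition 1.1.** A *generator* assigns to each $(t,\omega,x)\in[0,T]\times\Omega\times\mathbb X$ a non-empty set $F(t,\omega,x)\subseteq\mathbb R^N$ such that:

1. for each $(t,\omega)$, the graph of $F(t,\omega,\cdot)$ is closed;
2. there are progressive processes $(x^k,p^k)$, $k\in\mathbb N$, whose values at each $(t,\omega)$ form a dense subset of this graph;
3. there are $\gamma\in\mathbb H^2$ and $C\ge0$ with $|p|\le\gamma_t(\omega)+C|x|$ for all $p\in F(t,\omega,x)$.

**Theorem 1.2.** *For every generator $F$ and every $\xi\in L_T$ there is $\varphi\in\mathbb H^2$ such that the processes associated with $(\xi,\varphi)$ on $[0,T]$ satisfy*

$$\varphi_t\in\operatorname{conv}F(t,Y_t,Z_t)\qquad\text{a.e.}$$

A function that is continuous in $x$ and progressive in $(t,\omega)$ satisfies Conditions 1 and 2, with $x^k$ running through the rational points. This gives the following.

**Corollary 1.3.** *Let the filtration be Brownian. Let $f\colon[0,T]\times\Omega\times\mathbb X\to\mathbb R^N$ be progressive in $(t,\omega)$ and continuous in $x$, with $|f|\le\gamma+C|x|$ for some $\gamma\in\mathbb H^2$. Then (1) has a solution $(Y,Z)\in\mathbb H^2\times\mathbb H^2$ for every $\xi\in L_T$.*

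### 1.2 Approximate solutions

Fix a generator. Put $\bar\gamma=|\gamma|+2C$ and $\Gamma=\int_0^T\bar\gamma_r^2\,dr$, and define

$$\Delta(t,\omega,x,p)=1\wedge\inf\big\{\varepsilon>0\ \big|\ \operatorname{dist}\big(p,\operatorname{conv}F(t,\omega,B_\varepsilon(x))\big)<\varepsilon\big\}.$$

This function is 1-Lipschitz in $x$ and in $p$. It is progressive, because $\{p^k\mid |x^k-x|<\varepsilon\}$ is dense in $F(t,\omega,B_\varepsilon(x))$.

**Definition 1.4.** A *path* on $[s,t]$ is a pair $(\eta,\varphi)$ with $|\varphi|\le\bar\gamma+C|X|$ a.e. on $[s,t]$. Its *terminal value* is $\eta$, its *initial value* is $Y_s$, and its *defect* is $\mathbb E\int_s^t\Delta(r,X_r,\varphi_r)\,dr$.

For $\mathcal T\subseteq L_t$, let $\mathcal R^\varepsilon_{s,t}(\mathcal T)$ be the closure in $L_s$ of the set of initial values of paths with terminal value in $\mathcal T$ and defect less than $\varepsilon$. Put

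$$\mathcal R_{s,t}(\mathcal T)=\bigcap_{\varepsilon>0}\mathcal R^\varepsilon_{s,t}(\mathcal T),\qquad \mathcal R_{s,t}(\eta)=\mathcal R_{s,t}(\{\eta\}).$$

**Lemma 1.5.** *There is $C_0\ge1$ such that, for all $s<t$ and $\eta,\eta'\in L_t$:*

1. *every path $(\eta,\varphi)$ satisfies*
$$|Y_s|^2+\mathbb E_s\!\int_s^t(|X_r|^2+|\varphi_r|^2)\,dr\le C_0\,\mathbb E_s[|\eta|^2+\Gamma],\qquad\|Y_s-\mathbb E_s\eta\|\le C_0(1+\|\eta\|)\sqrt{t-s};$$
2. *for every path with terminal value $\eta$ there is one with terminal value $\eta'$ whose initial value and defect differ from those of the former by at most $C_0\|\eta-\eta'\|$;*
3. *there are paths with terminal value $\eta$ and arbitrarily small defect.*

The next proposition contains all that Section 2 uses about the generator.

**Proposition 1.6.** *Let $s<u<t$, $\eta\in L_t$, and let $\mathcal T\subseteq L_t$ be non-empty and stable.*

1. *$\mathcal R_{s,t}(\mathcal T)$ is closed, convex, and stable. $\mathcal R_{s,t}(\eta)$ is non-empty, and its elements satisfy $|y|^2\le C_0\mathbb E_s[|\eta|^2+\Gamma]$.*
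2. *If $y\in\mathcal R_{s,t}(\mathcal T)$, then $\inf_{\zeta\in\mathcal T}\|y-\mathbb E_s\zeta\|\le C_0(1+\sup_{\zeta\in\mathcal T}\|\zeta\|)\sqrt{t-s}$.*
3. *(Transitivity) If $\zeta\in\mathcal R_{u,t}(\mathcal T)$, then $\mathcal R_{s,u}(\zeta)\subseteq\mathcal R_{s,t}(\mathcal T)$.*
4. *(Closedness) If $\eta_n\to\eta$ in norm, $y_n\in\mathcal R_{s,t}(\eta_n)$, and $y_n\to y$ weakly, then $y\in\mathcal R_{s,t}(\eta)$.*
5. *(Locality) If $y\in\mathcal R_{s,t}(\eta)$, $y'\in\mathcal R_{s,t}(\eta')$, and $A\in\mathcal F_s$, then $1_Ay+1_{A^c}y'\in\mathcal R_{s,t}(1_A\eta+1_{A^c}\eta')$.*

Transitivity allows one to join two steps. The difficulty is the converse operation: splitting a step while keeping both end values.

## 2. Funnels

### 2.1 Minimal funnels

**Definition 2.1.** Let $s<t$. A *funnel* on $[s,t]$ with *apex* $\eta\in L_t$ is a family $\mathcal K=(\mathcal K_u)_{u\in[s,t]}$ such that:

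1. $\mathcal K_t=\{\eta\}$, and for $u<t$, $\mathcal K_u$ is a closed, convex, stable subset of $\mathcal R_{u,t}(\eta)$;
2. *(Totality)* $\mathcal R_{u,v}(\zeta)\cap\mathcal K_u\ne\emptyset$ for all $u<v$ in $[s,t]$ and all $\zeta\in\mathcal K_v$.

A funnel $\mathcal L$ on a subinterval *lies in* $\mathcal K$ iff $\mathcal L_u\subseteq\mathcal K_u$ on that subinterval. $\mathcal K$ is *minimal* iff no other funnel on $[s,t]$ lies in it.

By transitivity, the sets $\mathcal R_{u,t}(\eta)$ form a funnel with apex $\eta$. Every $\zeta\in\mathcal K_u$ satisfies $|\zeta|^2\le C_0\mathbb E_u[|\eta|^2+\Gamma]$. Hence each $\mathcal K_u$ is weakly compact and closed under countable pasting along $\mathcal F_u$-partitions, and the squares $|\zeta|^2$, $\zeta\in\bigcup_u\mathcal K_u$, are uniformly integrable. We write

$$C_{\mathcal K}=C_0\Big(1+\sup_u\sup_{\zeta\in\mathcal K_u}\|\zeta\|\Big).$$

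**Lemma 2.2.** *Let $\mathcal K$ be a funnel on $[s,t]$ and $s\le u<c\le t$.*

1. *For each $\zeta\in\mathcal K_c$, some minimal funnel on $[u,c]$ with apex $\zeta$ lies in $\mathcal K$. For $v\in(u,c)$, every minimal funnel on $[v,c]$ lying in $\mathcal K$ extends to a minimal funnel on $[u,c]$ lying in $\mathcal K$.*
2. *If $\mathcal K$ is minimal, then so is its restriction to $[u,t]$, and $\mathcal K_u\subseteq\mathcal R_{u,c}(\mathcal K_c)$.*
3. *Pasting minimal funnels on $[u,c]$ that lie in $\mathcal K$, along a countable partition in $\mathcal F_u$, gives a minimal funnel lying in $\mathcal K$.*

The key consequence of minimality is that shorter minimal funnels fill out the whole funnel.

**Proposition 2.3.** *Let $\mathcal K$ be a minimal funnel on $[s,t]$, $c\in(s,t]$, and let $\mathcal S$ be a stable, dense subset of $\mathcal K_c$. For $u\in[s,c)$, let $\mathcal U_u$ be the union of the sets $\mathcal L_u$ over all minimal funnels $\mathcal L$ on $[u,c]$ that lie in $\mathcal K$ and have their apex in $\mathcal S$. Then $\mathcal U_u$ is dense in $\mathcal K_u$.*

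### 2.2 Links and their refinement

**Definition 2.4.** Let $\mathcal K$ be a funnel on $[s,t]$. An element $y\in\mathcal K_s$ is *inner* iff there is an $\mathcal F_s$-measurable $\rho>0$ such that $y+\lambda(y-x)\in\mathcal K_s$ for all $x\in\mathcal K_s$ and all $\mathcal F_s$-measurable $\lambda\ge0$ with $\lambda|y-x|\le\rho$.

A pair $(y,\eta)$ is a *link* on $[s,t]$ iff $y$ is an inner element of $\mathcal K_s$ for some minimal funnel $\mathcal K$ on $[s,t]$ with apex $\eta$.

The following lemma relies on $N$ being finite.

**Lemma 2.5.** *The inner elements are dense in $\mathcal K_s$.*

Links are the steps that can be split.

**Proposition 2.6.** *Let $(y,\eta)$ be a link on $[s,t]$ and $s_k=s+2^{-k}(t-s)$. There are $\zeta_k\in L_{s_k}$, $k\ge0$, with $\zeta_0=\eta$, such that each $(\zeta_{k+1},\zeta_k)$ is a link on $[s_{k+1},s_k]$ and $y\in\mathcal R_{s,s_k}(\zeta_k)$ for all $k$.*

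The subdivision has no first interval. This is deliberate: $y$ is reached as a limit, so it need not be inner for any of the new funnels. Iterating the proposition defines $Y$ on a dense set of times, from which Theorem 1.2 follows (Subsection A.3).

## 3. Stochastic differential games

### 3.1 The model

Players $i=1,\dots,N$ have compact metric action spaces $\mathbb A^i$, with product $\mathbb A$. The data are a terminal payoff $\xi\in L_T$, a drift $b(t,\omega,a)\in\mathbb R^d$, and a running payoff $g(t,\omega,a)\in\mathbb R^N$. Both $b$ and $g$ are progressive in $(t,\omega)$ and continuous in $a$. Moreover, $b$ is bounded and $|g|\le\gamma$ for some $\gamma\in\mathbb H^2$.

A *strategy* of $i$ is a progressive $\mathbb A^i$-valued process. A profile $\alpha$ induces the measure $\mathbb P^\alpha$ whose density is the stochastic exponential of $\int b(r,\alpha_r)\cdot dW_r$ at $T$. Its payoffs from a stopping time $\tau\le T$ on are

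$$J_\tau(\alpha)=\mathbb E^\alpha\Big[\xi+\int_\tau^Tg(r,\alpha_r)\,dr\ \Big|\ \mathcal F_\tau\Big].$$

Thus, a state $d\chi=\sigma(t,\chi_{[0,t]})\,dW$ has drift $\sigma b$ under $\mathbb P^\alpha$. All data may depend on its whole past, and $\sigma$ may be degenerate.

**Definition 3.1.** A profile $\alpha$ is a *subgame-perfect equilibrium* iff $J^i_\tau(\alpha)\ge J^i_\tau(\beta^i,\alpha^{-i})$ almost surely, for all $i$, all strategies $\beta^i$, and all $\tau$. It is a *Nash equilibrium* iff this holds for $\tau=0$.

*Mixed strategies* are the strategies of the game with action spaces $\mathcal P(\mathbb A^i)$, in which $b$ and $g$ are integrated against product measures. Put $\mathbb M=\prod_i\mathcal P(\mathbb A^i)$.

An *instantaneous lottery* is a progressive $\mathcal P(\mathbb M)$-valued process $\lambda$. It generates the drift $\int b(t,m)\,\lambda_t(dm)$, and likewise the running payoff. A deviation of $i$ replaces $m^i$ in these integrals by a measurable function $\beta^i(t,\omega,m)$, progressive in $(t,\omega)$. Subgame-perfection is defined as above.

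In the language of vertically extended time [20], each instant has two levels. On the first, $m$ is drawn publicly. On the second, the players act independently. As for mixed strategies, only the law of the draw enters the dynamics.

### 3.2 Existence

Let $\mathcal N(t,\omega,z)\subseteq\mathbb A$ be the set of Nash equilibria of the static game with payoffs

$$H^i(t,\omega,z,a)=g^i(t,\omega,a)+z^i\cdot b(t,\omega,a).$$

The *Isaacs condition* says that $\mathcal N$ is never empty. The game is *additive* iff $b=\sum_jb_j(t,\omega,a^j)$ and $g=\sum_jg_j(t,\omega,a^j)$.

**Theorem 3.2.**

1. *Suppose that $\hat a(t,\omega,z)\in\mathcal N(t,\omega,z)$ is measurable for the product of the progressive and Borel $\sigma$-algebras, and that $H(t,\omega,z,\hat a(t,\omega,z))$ is continuous in $z$. Then a subgame-perfect equilibrium exists.*
2. *The same holds if the sets $H(t,\omega,z,\mathcal N(t,\omega,z))$ are non-empty and convex. In particular, every additive game has a subgame-perfect equilibrium in mixed strategies.*
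3. *Every game has a subgame-perfect instantaneous lottery.*

Part 1 removes the Markov and domination assumptions from the existence theorem of [9]. Parts 1 and 2 use no correlation device and no enlargement of the filtration.

### 3.3 A game without equilibrium

Identify $\mathbb R^2$ with $\mathbb C$. Let $\kappa\colon(0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[\frac12,1]$, and zero outside $(\frac14,2)$. Let $h\colon\mathbb R\to[0,1]$ be continuous and 1-periodic, and equal to $1_{[1/2,1)}$ on $[0,1)$ outside a set of measure $\varepsilon$. For $n\ge1$, put

$$\theta(t,\rho)=\pi\sum_{k\ge0}\kappa(2^k\rho)\,h(2^{k+n}t)\in[0,3\pi].$$

Let $\mathbb V=\{w\in\mathbb C\mid|w|\le1\}\times[0,3\pi]$, and define

$$A(w,\vartheta)=-w+2e^{\mathrm i\vartheta},\qquad\psi(t,q)=\big(q/|q|,\ \theta(t,|q|)\big)\in\mathbb V\quad(q\ne0),$$

with $\psi(t,0)=0$. Note that $|A|\ge1$ on $\mathbb V$.

Players $1,\dots,4$ choose in $[-1,1]$, and players $5,6$ choose in $\mathbb V$. Write

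$$p=a^1+\mathrm ia^2,\qquad p'=a^3+\mathrm ia^4,\qquad\mu=e^{\mathrm iW^1_t+t/2},\qquad q=-\mathrm i(p'/\mu-p).$$

Let $\xi=0$, $b=(a^1+a^2+a^3+a^4,0,\dots,0)$, and

$$\begin{aligned}
g^1+\mathrm ig^2&=A(a^5)-\tfrac12\big((a^1)^2+\mathrm i(a^2)^2\big),\\
g^3+\mathrm ig^4&=\mu\big(A(a^5)-\mathrm ip\big)-\tfrac12\big((a^3)^2+\mathrm i(a^4)^2\big),\\
g^5&=-|a^5-a^6|^2,\\
g^6&=-|a^5-a^6|^2-|q|\,|a^6-\psi(t,q)|^2.
\end{aligned}$$

These data are bounded, continuous functions of $(t,W^1_t,a)$. Each $H^j$ is strictly concave in $a^j$ on a compact convex set, so the Isaacs condition holds.

**Theorem 3.3.** *Let the filtration be Brownian, of any dimension $d\ge1$. For suitable $\varepsilon$, $n$, and $T$, this game has no Nash equilibrium in pure or mixed strategies.*

The actions of players $1$ to $4$ approximately reveal, through $q$, the continuation value $y\in\mathbb C$ of players $1$ and $2$. Players $5$ and $6$ respond in a way that forces $y\equiv0$. This would require $A(a^5)=0$, which a lottery achieves on average but no static equilibrium achieves.

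## Conclusion

Continuity and linear growth suffice for the solvability of finite systems of BSDEs. For games with controlled drift and symmetric information, path dependence is therefore no obstacle to exact subgame-perfect equilibrium. The remaining obstacle is non-convexity of the static equilibrium payoffs. It occurs already for Markovian data, and one public draw per instant always removes it.

The construction uses Zorn's lemma and gives no algorithm. Uniqueness fails already for ordinary differential equations, and it is not claimed that a prescribed sequence of discrete-time equilibria converges. Controlled volatility, private information, and quadratic growth are not covered.

## Appendix A. Proofs

### A.1 Section 1

For the processes associated with $(\eta,\varphi)$ and any $\beta\ge0$, Itô's formula gives

$$e^{\beta u}|Y_u|^2+\mathbb E_u\!\int_u^te^{\beta r}(\beta|Y_r|^2+|Z_r|^2)\,dr\le\mathbb E_u\Big[e^{\beta t}|\eta|^2+2\int_u^te^{\beta r}Y_r\cdot\varphi_r\,dr\Big]. \tag{2}$$

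As in [18], (2) and Banach's fixed point theorem yield the *Lipschitz theory*. Namely, let $f$ be progressive and uniformly Lipschitz in $x$, with $f(\cdot,0)\in\mathbb H^2$. Then every $\eta$ admits a unique $\varphi$ with $\varphi=f(\cdot,X)$. The map $\eta\mapsto(Y_s,X,\varphi)\in L_s\times\mathbb H^2\times\mathbb H^2$ is Lipschitz, with a constant depending only on $T$ and the Lipschitz constant of $f$.

We also use the *coins* $A_\delta=\{W^1_{s+\delta}>W^1_s\}$. For every square-integrable $U$,

$$\mathbb E_s[1_{A_\delta}U]\to\tfrac12\mathbb E_sU\quad\text{in }L^2\text{ as }\delta\downarrow0. \tag{3}$$

Indeed, $U$ may be replaced by $\mathbb E_{s+\delta}U$. This converges to $\mathbb E_sU$, and $A_\delta$ is independent of $\mathcal F_s$.

**Proof of Lemma 1.5.** (Ad 1) Insert $|\varphi|\le\bar\gamma+C|X|$ in (2), use Young's inequality, and take $\beta$ large. This gives the first estimate. The second follows from $Y_s-\mathbb E_s\eta=\mathbb E_s\int_s^t\varphi_r\,dr$ and the Cauchy–Schwarz inequality.

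(Ad 2) Let $f(r,x)$ be the projection of $\varphi_r$ onto the closed ball of radius $\bar\gamma_r+C|x|$ about zero. Then $f$ is $C$-Lipschitz and $\varphi=f(\cdot,X)$. The solution for $f$ with terminal value $\eta'$ is a path. The claim follows from the Lipschitz theory and the Lipschitz continuity of $\Delta$.

(Ad 3) For $n\ge1$, take a partition of unity $(\chi_j)$ on $\mathbb X$ consisting of lattice translates of one Lipschitz function, with $\chi_j$ supported in a ball $B_{1/n}(x_j)$. Let $p_j=p^k$ for the first $k$ with $|x^k-x_j|<1/n$, and put

$$f_n(r,x)=\sum_j\chi_j(x)\,p_j(r)\,1_{\{|p_j(r)|\le n\}}.$$

Then $f_n$ is bounded and Lipschitz, and $|f_n|\le\bar\gamma+C|x|$. Its solution with terminal value $\eta$ is therefore a path. Moreover, $\Delta(r,x,f_n(r,x))\le2/n$ whenever $\bar\gamma_r+C|x|\le n$. By Part 1, Chebyshev's inequality, and $\Delta\le1$, the defects tend to zero. ∎

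**Proof of Proposition 1.6.** (Ad 5) Two paths pasted along $A\in\mathcal F_s$ form a path whose defect is at most the sum of the two defects. This also shows that $\mathcal R_{s,t}(\mathcal T)$ is stable.

(Ad 1) Consider two paths with terminal values in $\mathcal T$, defects less than $\varepsilon$, and associated processes $Y^1,Y^2$. On $[s+\delta,t]$, follow the first on $A_\delta$ and the second on $A_\delta^c$. On $[s,s+\delta]$, set $\varphi=0$. This is a path with terminal value in $\mathcal T$.

As $\delta\downarrow0$, its initial value tends to $\frac12(Y^1_s+Y^2_s)$, since $Y^1,Y^2$ are right-continuous in $L^2$. By (3) and $\Delta\le1$, its defect tends to the mean of the two defects. Hence $\mathcal R^\varepsilon_{s,t}(\mathcal T)$ is closed and convex, and so is $\mathcal R_{s,t}(\mathcal T)$.

By Lemma 1.5, the nested sets $\mathcal R^\varepsilon_{s,t}(\eta)$ are non-empty and obey the stated bound. They are thus weakly compact, and their intersection is non-empty.

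(Ad 2) This follows from Lemma 1.5, Part 1.

(Ad 3) Let $y\in\mathcal R_{s,u}(\zeta)$. Take a path on $[u,t]$ with small defect, terminal value in $\mathcal T$, and initial value $\zeta'$ close to $\zeta$. Take a path on $[s,u]$ with small defect, terminal value $\zeta$, and initial value close to $y$. Change the terminal value of the latter to $\zeta'$ by Lemma 1.5, Part 2, and concatenate.

(Ad 4) Fix $\varepsilon>0$. By Lemma 1.5, Part 2, the distance from $y_n$ to $\mathcal R^\varepsilon_{s,t}(\eta)$ tends to zero. This set is weakly closed, so it contains $y$. ∎

### A.2 Section 2

We use three observations about a funnel $\mathcal K$ on $[s,t]$.

- **(O1)** If $c>s$ and $\zeta\in\mathcal K_c$, the sets $\mathcal K_u\cap\mathcal R_{u,c}(\zeta)$, $u<c$, form a funnel on $[s,c]$ with apex $\zeta$. This follows from transitivity.
- **(O2)** If a funnel $\mathcal L$ on $[v,t]$ lies in $\mathcal K$, the family equal to $\mathcal K$ on $[s,v)$ and to $\mathcal L$ on $[v,t]$ is a funnel.
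- **(O3)** If closed, convex, stable sets $\mathcal K'_u\subseteq\mathcal K_u$ agree with $\mathcal K_u$ for $u\ge c$ and satisfy totality for $u<v\le c$, they form a funnel. For $u<c<v$, pass through $\mathcal K_c$ and use transitivity.

**Proof of Lemma 2.2.** (Ad 1) Consider a totally ordered family of funnels $\mathcal K^j$ on one interval. If $\zeta\in\bigcap_j\mathcal K^j_v$ and $w<v$, the sets $\mathcal R_{w,v}(\zeta)\cap\mathcal K^j_w$ are nested, non-empty, and weakly compact. Hence the intersection of the family is a funnel. By Zorn's lemma, every funnel contains a minimal one. Applied to (O1), restricted to $[u,c]$, this gives the first claim.

Now let $\mathcal L$ be minimal on $[v,c]$, lying in $\mathcal K$. It lies in the funnel (O1) with the same apex. Extend $\mathcal L$ to $[u,c]$ by that funnel, using (O2), and take a minimal funnel in the extension. Its restriction to $[v,c]$ lies in $\mathcal L$, hence equals $\mathcal L$.

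(Ad 2) The first claim follows from (O2). For the second, replace $\mathcal K_w$ by $\mathcal K_w\cap\mathcal R_{w,c}(\mathcal K_c)$ for all $w<c$. By Proposition 1.6, Parts 1 and 3, and by (O3), this gives a funnel. By minimality, it equals $\mathcal K$.

(Ad 3) Let $\mathcal L^j$ be funnels on $[u,c]$ lying in $\mathcal K$, let $(A_j)$ be the partition, and put $\mathcal M_w=\{\sum_j1_{A_j}y_j\mid y_j\in\mathcal L^j_w\}$. These are closed, convex, stable subsets of $\mathcal K_w$. Within $\mathcal K$, locality extends to countable partitions by dominated convergence and closedness. Hence $\mathcal M$ is a funnel.

Suppose that all $\mathcal L^j$ are minimal, and that a funnel $\mathcal M'$ on $[u,c]$ lies in $\mathcal M$. Pasting $\mathcal M'$ on $A_j$ with $\mathcal L^j$ on $A_j^c$ gives a funnel lying in $\mathcal L^j$, hence equal to $\mathcal L^j$. Thus $1_{A_j}\mathcal M'_w=1_{A_j}\mathcal L^j_w$ for all $j$ and $w$. As $\mathcal M'_w$ is closed under countable pasting, $\mathcal M'=\mathcal M$. ∎

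**Proof of Proposition 2.3.** Put $\mathcal U_c=\mathcal S$. By Lemma 2.2, Part 3, each $\mathcal U_u$ is stable. By Part 1,

$$\mathcal R_{u,v}(\zeta)\cap\mathcal U_u\ne\emptyset\qquad\text{for }u<v\le c,\ \zeta\in\mathcal U_v. \tag{4}$$

(Convexity) Let $u<c$ and $y^j\in\mathcal L^j_u$, $j=1,2$, with $\mathcal L^j$ as in the definition of $\mathcal U_u$. Fix $v\in(u,c)$. By Lemma 2.2, Part 2, and Proposition 1.6, Part 2, there are $\zeta^j\in\mathcal L^j_v\subseteq\mathcal U_v$ with

$$\|y^j-\mathbb E_u\zeta^j\|\le2C_{\mathcal K}\sqrt{v-u}.$$

Paste $\zeta^1,\zeta^2$ along a coin on $[u,u+\delta]$, where $\delta\le v-u$. The result $\zeta$ belongs to $\mathcal U_v$. By (4), $\mathcal U_u$ contains a point within $C_{\mathcal K}\sqrt{v-u}$ of $\mathbb E_u\zeta$. Letting $\delta\downarrow0$ and using (3), we obtain

$$\operatorname{dist}\big(\tfrac12(y^1+y^2),\,\mathcal U_u\big)\le3C_{\mathcal K}\sqrt{v-u}.$$

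Letting $v\downarrow u$ shows that the closure $\overline{\mathcal U_u}$ is convex. It is therefore weakly compact.

(Totality) Let $u<v\le c$ and $\zeta\in\overline{\mathcal U_v}$. Choose $\zeta_n\in\mathcal U_v$ converging to $\zeta$, and $y_n\in\mathcal R_{u,v}(\zeta_n)\cap\mathcal U_u$. By closedness, any weak limit point of $(y_n)$ belongs to $\mathcal R_{u,v}(\zeta)\cap\overline{\mathcal U_u}$.

As $\overline{\mathcal U_c}=\mathcal K_c$, (O3) shows that the sets $\overline{\mathcal U_u}$, $u<c$, and $\mathcal K_u$, $u\ge c$, form a funnel. By minimality, it equals $\mathcal K$. ∎

**Proof of Lemma 2.5.** By [12, Theorem 3.1 and Lemma 1.1], a non-empty, closed, stable subset of $L_s$ contains a sequence $(y_j)_{j\ge1}$ such that the subset consists exactly of the square-integrable $\mathcal F_s$-measurable selections of $K(\omega)=\overline{\{y_j(\omega)\mid j\ge1\}}$. Apply this to $\mathcal K_s$. Almost surely, $K$ is convex and bounded by a square-integrable random variable.

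The point $\bar y=\sum_j2^{-j}y_j$ lies in the relative interior of $K$. Indeed, a linear form that is maximal over $K$ at $\bar y$ takes the same value at all $y_j$, and so is constant on $K$. Hence $y=(1-\varepsilon)x+\varepsilon\bar y$ lies in the relative interior for all $x\in\mathcal K_s$ and $\varepsilon\in(0,1)$. These elements are dense in $\mathcal K_s$.

For such $y$, let $\rho(\omega)$ be the largest number $1/m$, $m\ge1$ an integer, such that $y+\lambda(y-y_j)\in K$ for all $j$ and all rational $\lambda\ge0$ with $\lambda|y-y_j|<1/m$. It exists and is $\mathcal F_s$-measurable. As $K$ is closed, it has the property required in Definition 2.4. ∎

**Proof of Proposition 2.6.** Let $\mathcal K$ and $\rho$ be as in Definition 2.4. Call a finite or infinite sequence $\zeta_0=\eta,\zeta_1,\dots$ a *chain* iff each $(\zeta_{k+1},\zeta_k)$ is a link on $[s_{k+1},s_k]$ through a minimal funnel lying in $\mathcal K$.

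By Lemma 2.2, Part 1, and Lemma 2.5, every finite chain extends to an infinite one. Pastings of inner elements are inner for the pasted funnel. Hence, by Lemma 2.2, Part 3, chains $(\zeta_0,\dots,\zeta_m)$ can be pasted along countable partitions in $\mathcal F_{s_m}$.

(Step 1: end points are dense) Let $\mathcal S_k$ be the set of last elements of chains $(\zeta_0,\dots,\zeta_k)$. It is stable, and $\mathcal S_0=\mathcal K_t$. By induction, Proposition 2.3 and Lemma 2.5 show that $\mathcal S_k$ is dense in $\mathcal K_{s_k}$ for all $k$.

(Step 2: infinite chains converge) Put $e_k=C_{\mathcal K}\sqrt{s_k-s}$. For $l>k$, transitivity gives $\zeta_l\in\mathcal R_{s_l,s_k}(\zeta_k)$, whence $\|\zeta_l-\mathbb E_{s_l}\zeta_k\|\le e_k$. As $\mathbb E_{s_l}\zeta_k\to\mathbb E_s\zeta_k$, the chain is Cauchy in $L^2$. Its limit $x$ satisfies

$$\|x-\mathbb E_s\zeta_k\|\le e_k\qquad\text{for all }k. \tag{5}$$

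Choose $y_l\in\mathcal R_{s,s_l}(\zeta_l)\cap\mathcal K_s$. Then $\|y_l-x\|\le2e_l$, and $y_l\in\mathcal R_{s,s_k}(\zeta_k)$ for $l>k$. Hence

$$x\in\mathcal K_s\cap\mathcal R_{s,s_k}(\zeta_k)\qquad\text{for all }k.$$

It thus suffices to find an infinite chain with limit $y$.

(Step 3: limits are dense in $\mathcal K_s$) Let $w\in\mathcal K_s$. By Lemma 2.2, Part 2, Proposition 1.6, Part 2, and Step 1, there is $\zeta_k\in\mathcal S_k$ with $\|w-\mathbb E_s\zeta_k\|\le2e_k$. By (5), any infinite extension of the corresponding chain has its limit within $3e_k$ of $w$.

(Step 4: correction) Choose $\varepsilon_n\downarrow0$ such that $\|x-y\|\le\varepsilon_n$ implies $\mathbb P(|x-y|>2^{-n}\rho)\le2^{-n}$. We construct infinite chains $\zeta^n$, $n\ge1$, whose limits $x_n$ satisfy $\|x_n-y\|\le\varepsilon_n$. Step 3 provides $\zeta^1$.

Given $\zeta^n$, put

$$G_n=\{|x_n-y|\le2^{-n}\rho\},\qquad w=y+1_{G_n}(2^n-1)(y-x_n).$$

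Since $y$ is inner, $w\in\mathcal K_s$. By Step 3, there is a chain $\zeta'$ whose limit $w'$ satisfies $\|w'-w\|\le\varepsilon_{n+1}/4$. With $m_0=0$, choose $m=m_n>m_{n-1}$ such that

$$\|\zeta^n_m-x_n\|,\quad\|\zeta'_m-w'\|,\quad e_m\quad\text{are all at most }\varepsilon_{n+1}/4.$$

Using a Brownian increment, choose $B\in\mathcal F_{s_m}$ independent of $\mathcal F_s$ with $\mathbb P(B)=2^{-n}$. Put $A_n=B\cup G_n^c$. Then $\mathbb P(A_n)\le2^{1-n}$, and

$$\mathbb E_s[1_{A_n}w+1_{A_n^c}x_n]=y.$$

For $k\le m$, let $\zeta^{n+1}_k=1_{A_n}\zeta'_k+1_{A_n^c}\zeta^n_k$, and extend this finite chain to an infinite one. By (5) and the last two displays, its limit satisfies $\|x_{n+1}-y\|\le\varepsilon_{n+1}$.

(Step 5: passage to the limit) The events $E_n=\bigcap_{l\ge n}A_l^c$ belong to $\mathcal F_{s_{m_n}}$ and increase to an event of probability one. On $E_n$ we have $\zeta^l_k=\zeta^n_k$ for all $l\ge n$ and $k\le m_n$. Hence $\zeta_k=\lim_l\zeta^l_k$ exists almost surely.

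For each $n$, the sequence $(\zeta_0,\dots,\zeta_{m_n})$ is a pasting of chains along the partition $E_n,\ E_{n+1}\setminus E_n,\ \dots$, which lies in $\mathcal F_{s_{m_n}}$. Thus $\zeta$ is an infinite chain.

Finally, $\zeta_{m_n}=\zeta^n_{m_n}$ on $E_n$. Uniform integrability therefore gives $\|\zeta_{m_n}-\zeta^n_{m_n}\|\to0$. As $\zeta^n_{m_n}\to y$, the limit of $\zeta$ is $y$. ∎

### A.3 Theorem 1.2

(Step 1: values on a dense set) Take a minimal funnel on $[0,T]$ with apex $Y_T=\xi$, and an inner element $Y_0$. Apply Proposition 2.6 to this link, then to each of the resulting links, and so on.

The intervals of generation $n$ have disjoint interiors, have length at most $2^{-n}T$, and cover $[0,T]$ up to a countable set. Let $D_n$ be the set of end points of generations up to $n$. We obtain values $Y_s\in L_s$ on the countable dense set $D=\bigcup_nD_n$. We claim that

$$Y_s\in\mathcal R_{s,t}(Y_t)\qquad\text{for all }s<t\text{ in }D. \tag{6}$$

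This holds on $D_0$. Suppose that it holds on $D_n$, and let $s<t$ be in $D_{n+1}$. If both belong to one interval of generation $n$, use Proposition 2.6 and transitivity. Otherwise, let $s'=s$ if $s\in D_n$, and let $s'$ be the right end of the generation-$n$ interval containing $s$ if not. Define $t'$ likewise using the left end. Then $s\le s'\le t'\le t$, and transitivity gives (6).

(Step 2: paths through these values) Take finite sets $\Pi_n\uparrow D$ containing $0$ and $T$. Their mesh $|\Pi_n|$ tends to zero. Apply (6) to consecutive points of $\Pi_n$, and concatenate backward using Lemma 1.5, Part 2. This gives paths $(\xi,\varphi^n)$ on $[0,T]$ with defect at most $1/n$ and

$$\|Y^n_s-Y_s\|\le1/n\qquad\text{for all }s\in\Pi_n.$$

By Lemma 1.5, $(\varphi^n)$ is bounded in $\mathbb H^2$. Along a subsequence, it converges weakly to some $\varphi$. Let $\bar X=(\bar Y,\bar Z)$ be associated with $(\xi,\varphi)$. Then $Y^n_s\to\bar Y_s$ weakly, so $\bar Y_s=Y_s$ for $s\in D$.

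(Step 3: strong convergence) For $r\in[0,T]$, let $s$ be the first point of $\Pi_n$ with $s\ge r$. Then

$$Y^n_r-\bar Y_r=\mathbb E_r\Big[Y^n_s-Y_s+\int_r^s(\varphi^n-\varphi)\,du\Big].$$

Hence $\sup_r\|Y^n_r-\bar Y_r\|\le1/n+|\Pi_n|^{1/2}\|\varphi^n-\varphi\|_{\mathbb H^2}\to0$. Inequality (2), applied to the difference with $\beta=0$, gives

$$\|Z^n-\bar Z\|_{\mathbb H^2}^2\le2\,\|Y^n-\bar Y\|_{\mathbb H^2}\,\|\varphi^n-\varphi\|_{\mathbb H^2}\to0.$$

(Step 4: the inclusion) Along a further subsequence, $X^n\to\bar X$ and $\Delta(\cdot,X^n,\varphi^n)\to0$ a.e. The map $F(t,\omega,\cdot)$ is locally bounded with closed graph, hence upper semicontinuous with compact values. Therefore

$$\operatorname{dist}\big(\varphi^n,\operatorname{conv}F(\cdot,\bar X)\big)\to0\qquad\text{a.e.}$$

By Mazur's lemma, suitable convex combinations of the tails of $(\varphi^n)$ converge to $\varphi$ a.e. Thus $\varphi\in\operatorname{conv}F(\cdot,\bar X)$ a.e. ∎

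### A.4 Section 3

We use the following form of measurable selection [4, Chapter III]. Let $S$ be a $\sigma$-compact Polish space, and let $c(t,\omega,\cdot)\ge0$ be continuous on $S$ and progressive in $(t,\omega)$. Then there are countably many progressive $S$-valued processes whose values form a dense subset of the zero set of $c(t,\omega,\cdot)$ whenever that set is non-empty. The required measurability holds because the zero set meets a compact set iff the infimum of $c$ over that set vanishes.

**Proof of Theorem 3.2.** (Verification) Let $(Y,Z)$ be associated with $(\xi,\varphi)$. Consider any profile, lottery, or deviation, with resulting drift $\tilde b$, running payoff $\tilde g$, measure $\tilde{\mathbb P}$, and payoff $\tilde J$.

By Girsanov's theorem, $\int Z\,(dW-\tilde b\,dr)$ and $M$ are local $\tilde{\mathbb P}$-martingales. They are martingales, since their running suprema and the density are in $L^2(\mathbb P)$. Hence

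$$Y^i_\tau-\tilde J^i_\tau=\tilde{\mathbb E}\Big[\int_\tau^T\big(\varphi^i_r-\tilde g^i_r-Z^i_r\cdot\tilde b_r\big)\,dr\ \Big|\ \mathcal F_\tau\Big]. \tag{7}$$

Suppose that $\varphi=H(\cdot,Z,\alpha)$ and $\alpha\in\mathcal N(\cdot,Z)$ a.e. Then the integrand in (7) vanishes for $\alpha$ and is non-negative for each deviation of $i$. So $\alpha$ is subgame-perfect. The same holds for a lottery $\lambda$ that is concentrated on the mixed static equilibria at $Z$ and satisfies $\varphi=\int H(\cdot,Z,m)\,\lambda(dm)$.

(Ad 1) Apply Theorem 1.2 to the function $H(t,\omega,z,\hat a(t,\omega,z))$, and put $\alpha=\hat a(\cdot,Z)$.

(Ad 2) The set $\mathcal N(t,\omega,z)$ is the zero set in $a$ of

$$c(t,\omega,z,a)=\sum_i\Big(\max_{\tilde a^i}H^i(t,\omega,z,\tilde a^i,a^{-i})-H^i(t,\omega,z,a)\Big).$$

By compactness of $\mathbb A$ and selection in the variable $(z,a)$, the map $F(t,\omega,y,z)=H(t,\omega,z,\mathcal N(t,\omega,z))$ is a generator. Let $\varphi$ be given by Theorem 1.2. By convexity, $c(\cdot,Z,a)+|H(\cdot,Z,a)-\varphi|$ has a zero in $a$, a.e. Any progressive selection $\alpha$ of these zeros is an equilibrium.

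In the mixed extension of an additive game, $H$ is affine in $m$. Each player's set of best replies is convex and independent of the others' actions. Thus $\mathcal N$ is non-empty and convex, and so is its image under $H$.

(Ad 3) Form $c$ and $F$ for the mixed extension. Static equilibria exist, since every game with compact metric action spaces and continuous payoffs has a mixed equilibrium [7]. Let $\varphi$ be given by Theorem 1.2. Since $\varphi\in\operatorname{conv}F(\cdot,Y,Z)$, the function

$$\mathcal P(\mathbb M)\ni\lambda\mapsto\int c(\cdot,Z,m)\,\lambda(dm)+\Big|\int H(\cdot,Z,m)\,\lambda(dm)-\varphi\Big|$$

has a zero a.e. A progressive selection of zeros is the required lottery. ∎

**Proof of Theorem 3.3.** Let $T\le1$. The letter $C$ and the symbol $O$ now refer to constants depending only on $\kappa$. A dot denotes the real inner product on $\mathbb C$.

(Step 1: a Lyapunov function) Let $\rho\in[2^{-k-1},2^{-k}]$, $k\ge0$. Only the terms with indices $k-1,k,k+1$ can contribute to $\theta(t,\rho)$, and $\kappa(2^k\rho)=1$. Thus $\theta(\cdot,\rho)$ has the period $2^{1-k-n}\le4\cdot2^{-n}\rho$. Moreover, $|\partial_\rho^j\theta|\le C\rho^{-j}$ for $j=1,2$.

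Put $\nu(\rho)=\int_0^1e^{\mathrm i\theta(t,\rho)}\,dt$. If $h$ were the periodic extension of $1_{[1/2,1)}$, the factors $h(2^{l+n}t)$ would be independent binary digits of $t$. The term $l=k$ would then force $\nu(\rho)=0$. Hence $|\nu(\rho)|\le6\varepsilon$.

For $\rho\in(0,1]$ and $0<|y|\le1$, define

$$\chi(t,\rho)=2\int_0^t\big(e^{\mathrm i\theta(r,\rho)}-\nu(\rho)\big)\,dr,\qquad V(t,y)=|y|^2+2\,y\cdot\chi(t,|y|),$$

and $V(t,0)=0$. By periodicity, $|\partial_\rho^j\chi|\le C2^{-n}\rho^{1-j}$ for $j=0,1,2$. For large $n$, therefore, $V$ is $C^1$ with Lipschitz spatial gradient, and

$$\tfrac12|y|^2\le V\le2|y|^2,\qquad|D_yV-2y|\le C2^{-n}|y|,\qquad D^2_yV\ge I\ \text{ for }y\ne0.$$

For $a\in\mathbb V$, put $B(t,y,a)=\partial_tV-D_yV\cdot A(a)$. Always $|B|\le C|y|$. Now let $c\in(0,\frac12)$, $y\ne0$, and $|q-y|\le c|y|$. Then

$$A(\psi(t,q))=-\frac y{|y|}+2e^{\mathrm i\theta(t,|y|)}+O(c),\qquad\partial_tV=4\,y\cdot\big(e^{\mathrm i\theta(t,|y|)}-\nu(|y|)\big).$$

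The oscillating terms cancel in $B$. We can thus fix $c$ and $\varepsilon$ small and $n$ large such that

$$B(t,y,\psi(t,q))=|y|\big(2+O(c+\varepsilon+2^{-n})\big)\ge0. \tag{8}$$

(Step 2: necessary conditions) Suppose that $m$ is a Nash equilibrium in mixed strategies. Let $(Y,Z)$ solve the linear equation $\varphi=H(\cdot,Z,m)$ with $Y_T=0$. By (7), $Y=J(m)$, so $|Y|\le CT$.

By strict concavity, $H^j(\cdot,Z,a^j,m^{-j})$ has a unique maximiser in $a^j$, which is progressive. Apply (7) with $\tau=0$ to the deviation to this maximiser. It follows that $m^j$ is a.e. the point mass there. Thus $m$ is a pure profile $\alpha$ with $\alpha\in\mathcal N(\cdot,Z)$ a.e.

Let $z=(z_1,\dots,z_4)$ be the components of $Z^1,\dots,Z^4$ along $W^1$. For $j\le4$, the action $\alpha^j$ is the projection of $z_j$ onto $[-1,1]$. Furthermore, $\alpha^5=\alpha^6$, and this action equals $\psi(t,q)$ if $q\ne0$. Put

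$$y=Y^1+\mathrm iY^2,\qquad\delta=Y^3+\mathrm iY^4-\mu y,\qquad\sigma=z_1+\mathrm iz_2,\qquad\sigma'=z_3+\mathrm iz_4-\mu(\mathrm iy+\sigma).$$

Since $|\alpha^j|\le|z_j|$ and $|\alpha^j-z_j|\le z_j^2$ for $j\le4$,

$$H^1+\mathrm iH^2=A(\alpha^5)+O(|z|^2),\qquad H^3+\mathrm iH^4=\mu\big(A(\alpha^5)-\mathrm i\sigma\big)+O(|z|^2).$$

As $d\mu=\mathrm i\mu\,dW^1$, Itô's formula gives

$$dy=\big(-A(\alpha^5)+O(|z|^2)\big)\,dt+\sigma\,dW^1+\cdots,\qquad d\delta=O(|z|^2)\,dt+\sigma'\,dW^1+\cdots, \tag{9}$$

where the dots stand for integrals against $W^2,\dots,W^d$.

If $|z|\le1$, then $q=y-\mathrm i\sigma'/\mu$, so $|q-y|\le|\sigma'|$. For $T$ so small that $|y|\le\frac12$, (8) therefore implies

$$B(t,y,\alpha^5)\ge-C|y|\big(1_{\{|\sigma'|>c|y|\}}+1_{\{|z|>1\}}\big). \tag{10}$$

(Step 3: the contradiction) For constants $K,L\ge1$, put

$$R=\big(V(t,y)+L^2|\delta|^2\big)^{1/2},\qquad\Phi=R^3+K|\delta|^2.$$

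Then $|y|\le2R$ and $L|\delta|\le R\le2|y|+L|\delta|$. Along the process, $R\le CLT$. Moreover,

$$|D_y\Phi|+|D_\delta\Phi|\le C(LR+K/L)\,R.$$

The function $\Phi$ is $C^1$ with locally Lipschitz spatial gradient. Almost everywhere, its spatial Hessian dominates the continuous matrix $\operatorname{diag}(R\,I,\,2K\,I)$. Apply Itô's formula to spatial mollifications of $\Phi$ and pass to the limit. By (9), the increments of $\mathbb E\Phi$ are at least the integrated expectation of

$$\Lambda=\tfrac32R\,B+\tfrac12R|\sigma|^2+K|\sigma'|^2-C(LR+K/L)\,R\,|z|^2.$$

We have the three elementary bounds

$$R|y|\,1_{\{|z|>1\}}\le2R^2|z|^2,\qquad R|y|\,1_{\{|\sigma'|>c|y|\}}\le3c^{-2}|\sigma'|^2+L^2\Phi,\qquad|z|^2\le C(R^2+|\sigma|^2+|\sigma'|^2).$$

Together with (10), they give, for a constant $C_1$ independent of $K$, $L$, and $T$,

$$\Lambda\ge\tfrac12R|\sigma|^2+(K-C_1c^{-2})|\sigma'|^2-C_1L^2\Phi-C_1(LR+K/L)\,R\,\big(R^2+|\sigma|^2+|\sigma'|^2\big).$$

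Choose $K=1+C_1c^{-2}$. Next choose $L$ with $C_1K/L\le\frac14$. Finally choose $T$ so small that $R\le1$ and $C_1LR\le\frac14$. None of these choices depends on the equilibrium. They yield

$$\Lambda\ge-(C_1L^2+1)\,\Phi.$$

Since $\Phi_T=0$, it follows that $\mathbb E\Phi_t\le(C_1L^2+1)\int_t^T\mathbb E\Phi_r\,dr$. Gronwall's lemma gives $\Phi\equiv0$. Hence $Y^1,\dots,Y^4$ vanish, and $z=0$ a.e. Now (9) forces $A(\alpha^5)=0$ a.e., contradicting $|A|\ge1$. ∎
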